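# Quantum codes of constant rate and square-root distance from arithmetic hyperbolic 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guth and Lubotzky showed that covers of a closed arithmetic hyperbolic 4-manifold give homological LDPC quantum codes with parameters $[[n,\Omega(n),\Omega(n^\varepsilon)]]$. The best known exponent was $1/5$, and for their congruence covers they give the upper bound $3/10$. We obtain the exponent $1/2$. We construct covers $M$ of a fixed closed arithmetic hyperbolic 4-manifold in which every homologically nontrivial mod 2 two-cycle has area at least $c\sqrt{\operatorname{vol}M}$. The covers are pulled back from a product of four random graphs.

## 1. Introduction

All homology has coefficients in $\mathbb Z_2$. For a closed Riemannian manifold $M$, let $\operatorname{sys}_2(M)$ be the infimal area of a homologically nontrivial Lipschitz 2-cycle. A triangulation of $M$ defines a CSS code with parameters $[[n,k,d]]$. Here $n$ is the number of triangles, $k=\dim H_2(M)$, and $d$ is the least weight of a nontrivial 2-cycle or 2-cocycle.

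### Previous results

Guth and Lubotzky [GL] proved that congruence covers of an arithmetic hyperbolic 4-manifold give LDPC codes with $k=\Omega(n)$ and $d=\Omega(n^\varepsilon)$ for some $\varepsilon>0$. Thus $kd^2\ge n^{1+\varepsilon'}$, which answered a question of Zémor.

Murillo [Mu] obtained $d=\Omega(n^{1/5})$ using congruence subgroups of spin groups. To our knowledge this is the best previous bound for hyperbolic 4-manifolds. Londe and Leverrier [LL] gave a regularly tessellated family with $d=\Omega(n^{1/10})$. The recent hyperbolic color codes of Hasegawa and Yamasaki [HY] also have exponent $1/5$ in dimension four.

That approach has two limitations. First, Guth and Lubotzky observe that their covers have $d=O(n^{3/10})$ [GL, end of §4]. Second, the lower bounds come from Anderson's estimate $\operatorname{sys}_2\ge c\,e^{R}$, where $R$ is the injectivity radius. Since $\operatorname{vol}M\ge c\,e^{3R}$ for $R\ge1$, this estimate cannot give an exponent above $1/3$ for any hyperbolic 4-manifolds.

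More is known outside hyperbolic geometry. Tillich and Zémor [TZ] constructed LDPC codes of constant rate and distance $\Omega(\sqrt n)$, and Panteleev and Kalachev [PK] reached linear distance. Freedman and Hastings [FH] turn sparsely liftable codes into simply connected 11-manifolds. These constructions do not produce hyperbolic manifolds.

### New results

**Theorem 1.** *There are a closed orientable arithmetic hyperbolic 4-manifold $M_0$, a constant $c>0$, and connected finite covers $M_j\to M_0$ with $\operatorname{vol}M_j\to\infty$, such that*
$$
\dim H_2(M_j)\ge \frac{3}{4\pi^2}\operatorname{vol}M_j-2,
\qquad
\operatorname{sys}_2(M_j)\ge c\,(\operatorname{vol}M_j)^{1/2}.
$$

**Corollary 2.** *Fix a smooth triangulation of $M_0$ and pull it back to the $M_j$. The resulting homological codes are LDPC, with parameters*
$$[[\,n,\ \Omega(n),\ \Omega(\sqrt n)\,]].$$
*In particular, $kd^2=\Omega(n^2)$.*

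Hyperbolic 4-manifolds therefore attain the Tillich–Zémor parameters, with which Guth and Lubotzky compared their codes. The construction is probabilistic. We do not claim that the exponent $1/2$ is optimal.

The proof has two independent parts, linked by the following definition. Recall that a subgroup is *separable* if it is an intersection of subgroups of finite index.

**Definition.** Let $M_0=\Gamma\backslash\mathbb H^4$ be a closed hyperbolic manifold. A *$q$-tree system* on $M_0$ consists of

- a smooth triangulation $K$ of $M_0$, with lift $\widetilde K$ to $\mathbb H^4$;
- actions of $\Gamma$ without inversions on simplicial trees $T_1,\dots,T_q$, which need not be locally finite;
- equivariant simplicial maps $f_i:\widetilde K\to T_i$.

These must satisfy two conditions.

**(T1)** Every vertex stabilizer of every $T_i$ is separable in $\Gamma$.

**(T2)** For every $D$ there is a polynomial $g_D$ with the following property. Fix a vertex $u$ of $\widetilde K$. Consider the edge paths from $u$ of length at most $r$ along which every $f_i$ stays within distance $D$ of $f_i(u)$. These paths have at most $g_D(r)$ different endpoints.

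**Theorem 3.** *Suppose $M_0$ has a $q$-tree system. Then there are $c,C>0$ such that, for every sufficiently large integer $m$, some connected finite cover $M$ of $M_0$ satisfies*
$$\operatorname{vol}M\le Cm^q,\qquad \operatorname{sys}_2(M)\ge cm^2.$$

**Theorem 4.** *Some closed orientable manifold tessellated by right-angled hyperbolic 120-cells has a 4-tree system.*

To prove Theorem 3 we pull back random covers of $q$ finite graphs. In a subcomplex with at most $cm^2$ vertices, we find a null-homotopic subgraph that contains an edge of almost every triangle. Collapsing this subgraph and straightening the triangles makes any small cycle smaller.

The five-coloring of the facets of the 120-cell directly gives a 5-tree system, and hence the exponent $2/5$. To prove Theorem 4 we distribute the fifth color among the other four trees.

Several ingredients are classical. Trees dual to color classes of walls appear in Dranishnikov–Januszkiewicz [DJ]. Straightening is due to Gromov and Thurston, and our use of it is in the spirit of Gromov's vanishing theorem [Gr]. We also use the standard first-moment estimate for random lifts of graphs (see [AL] for the model) and the ball-growing argument of [Aw].

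## 2. Random covers of graphs

**Lemma 5.** *Let $Y$ be a finite connected graph and let $\ell\ge1$ be an integer. There are $\delta,C>0$ such that, for every large $m$, $Y$ has a cover $X$ of degree at most $Cm$, without loops or multiple edges, with the following property.*

*Let $X'\subset X$ be a subgraph with at most $\delta m$ vertices and with nonnegative edge weights. One can delete edges carrying at most a fraction $2/\ell$ of the total weight so that every remaining component of $X'$ is a tree of diameter at most $2\ell$.*

*Proof.* Free groups are residually finite, so after passing to a fixed finite cover we may assume that $Y$ has girth at least $2\ell+2$. Let $Y$ have $N$ vertices and maximum degree $b$. Form an $m$-sheeted cover $X$ by choosing an independent uniform permutation for each edge. Put $\eta=1/(2\ell)$.

Let $1\le v\le m/6$ and $t=\lfloor(1+\eta)v\rfloor+1$, so that $t\le m/2$. Any $t$ prescribed edges are all present with probability at most $(2/m)^t$. To prescribe $t$ edges inside a set of $v$ vertices, it suffices to choose $t$ of its at most $bv$ half-edges and the other endpoint of each. So the probability that some $v$ vertices span at least $t$ edges is at most
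$$
\binom{Nm}{v}2^{bv}\Big(\frac{2v}{m}\Big)^{t}\le\Big(C_1\Big(\frac vm\Big)^{\eta}\Big)^{v},
\qquad C_1=eN2^{b+2}.
$$
Choose $\delta\le1/6$ with $C_1\delta^\eta\le1/3$. The sum of these probabilities over $1\le v\le\delta m$ is at most $1/2$. We can therefore fix $X$ so that every set of $v\le\delta m$ vertices spans at most $(1+\eta)v$ edges.

Such a set in fact spans at most $(1+1/\ell)(v-1)$ edges. For $v\ge2\ell+2$ this follows from the previous bound. For smaller $v$ the set spans a forest.

Build a spanning forest of $X'$ greedily, in order of decreasing weight. For each $s\ge0$, it contains a spanning forest of the graph formed by the edges of weight greater than $s$. Applying the last bound to the components of that graph, we see that the forest contains at least a fraction $(1+1/\ell)^{-1}$ of these edges. Integrating over $s$ shows that the forest omits at most a fraction $1/\ell$ of the total weight.

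Finally, root each tree of the forest and sort its edges into $\ell$ classes by depth modulo $\ell$. Delete the lightest class. This costs at most a further fraction $1/\ell$, and it leaves trees of diameter at most $2\ell$. ∎

## 3. Proof of Theorem 3

### 3.1 Straightening

Give every cover of $M_0$ the triangulation pulled back from $K$. Write $|z|$ for the number of triangles in a simplicial 2-chain $z$. We use the Federer–Fleming deformation theorem [FF] in its standard mod 2 form.

**(FF)** *There is $C_0=C_0(M_0,K)$ such that, in every finite cover of $M_0$, a Lipschitz 2-cycle of area $A$ is homologous to a simplicial cycle $z$ with $|z|\le C_0A$.*

One projects radially from a suitable point in each 4-simplex, then in each 3-simplex, and keeps the triangles covered with odd degree. The constant depends only on the shapes of the simplices, so it is the same for all covers.

**Lemma 6.** *Let $z$ be a simplicial 2-cycle in a finite cover $M$ of $M_0$. Let $H$ be a subgraph of the 1-skeleton of $M$ in which every loop is null-homotopic in $M$. Suppose that at most $t$ triangles of $z$ have no edge in $H$. Then $z$ is homologous to a simplicial cycle with at most $\pi C_0t$ triangles.*

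*Proof.* Add isolated vertices so that $H$ contains all vertices of $M$. The group $\pi_1M$ acts freely on the set of components of the preimage of $H$ in $\mathbb H^4$. Choose a point of $\mathbb H^4$ for each component, equivariantly, and send each vertex to the point chosen for its component.

Extend this map over simplices by straight simplices, using barycentric coordinates in the hyperboloid model. The result is equivariantly homotopic to the identity along geodesics. It therefore descends to a map of $M$ that takes $z$ to a homologous cycle.

Each triangle goes to a geodesic triangle, of area at most $\pi$. A triangle with an edge in $H$ has two vertices with the same image, so its image has area zero. Now apply (FF). ∎

### 3.2 The covers

The order in which the constants are chosen matters. Let $\Delta$ be the maximum vertex degree of $K$. First fix an integer
$$
\ell>3\pi C_0(q+1)^2\Delta^2. \tag{1}
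$$
Then use (T2) to fix an integer $R\ge1$ with
$$
g_{2\ell}(R)<(1+1/\ell)^R. \tag{2}
$$

Let $B(u)$ be the ball of radius $R$ about a vertex $u$ in the 1-skeleton of $\widetilde K$. There is a normal subgroup $\Gamma_1\subset\Gamma$ of finite index with the following property.

**(∗)** *For all $u$ and $i$, distinct vertices of $B(u)$ are inequivalent under $\Gamma_1$, and so are distinct vertices of the subtree $f_i(B(u))$.*

Indeed, suppose that $x$ and $\gamma x$ are distinct vertices of $\widetilde K$ or of $T_i$. The stabilizer $\Gamma_x$ is separable, by residual finiteness in the first case and by (T1) in the second. So some normal subgroup $\Gamma'$ of finite index has $\gamma\notin\Gamma'\Gamma_x$, which means $\gamma x\notin\Gamma'x$. Only finitely many pairs of vertices occur in (∗), up to the action of $\Gamma$. Intersecting the corresponding subgroups gives $\Gamma_1$.

Put $M_1=\Gamma_1\backslash\mathbb H^4$ and $Y_i=\Gamma_1\backslash f_i(\widetilde K)$. Each $Y_i$ is a finite connected graph, and $f_i$ descends to a map $M_1\to Y_i$. Let $b\ge2$ bound the vertex degrees of all the $Y_i$, and put $\Lambda=b\ell$.

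Apply Lemma 5 to obtain covers $X_i\to Y_i$, with a common $\delta$ and a common large $m$. Pull back the covering $\prod X_i\to\prod Y_i$ to $M_1$, and let $M$ be a connected component of the result. Then
$$\operatorname{vol}M\le Cm^q.$$
None of $\ell,R,\Lambda,\delta,C$ depends on $m$.

There are maps $\psi_i:M\to X_i$ lifting the maps $M_1\to Y_i$. They send each edge to an edge or a vertex. Since $f_i$ is a simplicial map to a tree, **each $\psi_i$ collapses at least one edge of every triangle**.

### 3.3 Cutting a small subgraph

**Proposition 7.** *Let $Z$ be a subgraph of the 1-skeleton of $M$ with $V\le\delta^2\Lambda^{-\ell}m^2$ vertices. There are a set $E$ of at most $(q+1)^2\Delta V/\ell$ edges and a subgraph $H\subset Z$ such that:*

1. *every loop in $H$ is null-homotopic in $M$;*
2. *every triangle whose three edges lie in $Z\setminus E$ has an edge in $H$.*

*Proof.* We delete edges in three steps, and $E$ is the set of all deleted edges.

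Call a connected subgraph *$i$-bounded* if its image under $\psi_i$ is a tree of diameter at most $2\ell$. Suppose a subgraph $Z'$ has an image in $X_i$ with at most $\delta m$ vertices. Weight each edge of the image by its number of preimages in $Z'$, and apply Lemma 5. We can then delete at most a fraction $2/\ell$ of the edges of $Z'$ so that all remaining components are $i$-bounded. Call this operation *$i$-trimming*.

**Step 1: separate heavy fibers from light fibers.** Fix $i$. For a vertex $x$ of $X_i$, the *fiber* over $x$ is the subgraph of $Z$ spanned by the vertices that map to $x$. Let $w(x)$ be its number of vertices.

Put $a_j=\delta m\Lambda^{-j}$. The intervals $(a_{j+1},a_j]$ for $0\le j<\ell$ are disjoint. So we can choose $j$ in this range with
$$\sum_{x:\ a_{j+1}<w(x)\le a_j}w(x)\le V/\ell.$$
Call $x$ *heavy* if $w(x)>a_j$, and *light* otherwise. Then:

- every light fiber has at most $\delta m$ vertices;
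- there are at most $V/a_j\le\delta m$ heavy vertices in $X_i$.

Delete all edges of $Z$ that join the fiber over a light vertex $x$ to the fiber over a heavy vertex $y$. Those with $w(x)>a_{j+1}$ number at most $\Delta V/\ell$. For the others $w(x)<w(y)/\Lambda$, so they number at most
$$\sum_y b\,\Delta\,w(y)/\Lambda\le\Delta V/\ell.$$
Doing this for every $i$ deletes at most $2q\Delta V/\ell$ edges.

**Step 2: trim.** For each $i$, perform the following operations on subgraphs of the original graph $Z$.

- Apply $i$-trimming to the subgraph spanned by all the heavy fibers of $\psi_i$.
- Apply $j$-trimming to each light fiber of $\psi_i$, for every $j\ne i$.

The two bounds in Step 1 show that these operations are possible. The graph $Z$ has at most $\Delta V/2$ edges, and the fibers of a given $\psi_i$ are disjoint. So altogether at most $q^2\Delta V/\ell$ edges are deleted in this step.

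Let $Z'$ be a component of what remains after Steps 1 and 2. For each $i$, it lies either entirely over heavy vertices of $X_i$ or entirely over light ones. We define a spanning subgraph $H_0$ of $Z$ by treating each such $Z'$ as follows.

- If $Z'$ is heavy for every $i$, put all its edges in $H_0$. In this case $Z'$ is $i$-bounded for every $i$.
- Otherwise, choose one $i$ for which $Z'$ is light. Put in $H_0$ those edges of $Z'$ that $\psi_i$ collapses. Each resulting component lies in a single light fiber of $\psi_i$. It is trivially $i$-bounded, and it is $j$-bounded for $j\ne i$ by the trimming.

Thus every component of $H_0$ is $i$-bounded for all $i$. Moreover, every triangle whose three edges survive Steps 1 and 2 has an edge in $H_0$, because each $\psi_i$ collapses one of its edges.

**Step 3: cut $H_0$ into small balls.** We claim that a ball of radius $R$ in the graph $H_0$ has at most $g_{2\ell}(R)$ vertices.

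Fix a lift $u$ of its center. Take a path in $H_0$ of length at most $R$ from the center, and lift it to a path from $u$ to some vertex $u'$. Its image in $X_i$ lies in a tree of diameter at most $2\ell$. Hence its image in $Y_i$ is homotopic, relative to its endpoints, to a path of length at most $2\ell$.

By (∗), the subtree $f_i(B(u))$ embeds in $Y_i$. So the geodesic from $f_i(u)$ to $f_i(u')$ maps to the unique reduced path in that homotopy class, and it has length at most $2\ell$. This holds for every $i$ and for every initial segment of the path. The claim now follows from (T2).

Choose a vertex of $H_0$, and let $B_r$ be the set of vertices at distance at most $r$ from it in $H_0$. By the claim and (2), there is $r<R$ with
$$|B_{r+1}|\le(1+1/\ell)|B_r|.$$
Delete the edges of $H_0$ that leave $B_r$. There are at most $\Delta|B_{r+1}\setminus B_r|\le\Delta|B_r|/\ell$ of them. Set $B_r$ aside and repeat in the remaining graph, whose balls obey the same bound. In total this deletes at most $\Delta V/\ell$ edges.

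Let $H$ be what remains of $H_0$. Each component of $H$ has radius less than $R$, so by (∗) it lifts to $\widetilde K$. This proves the first assertion. The second follows from the corresponding property of $H_0$. Finally,
$$|E|\le(2q+q^2+1)\Delta V/\ell. \qquad ∎$$

### 3.4 Conclusion

Let $z$ have the least number of triangles among the simplicial cycles in a nonzero class of $H_2(M)$. Suppose that $3|z|\le\delta^2\Lambda^{-\ell}m^2$.

Apply Proposition 7 to the 1-skeleton of the support of $z$, which has $V\le3|z|$ vertices. Each edge lies in at most $\Delta$ triangles. So at most $3(q+1)^2\Delta^2|z|/\ell$ triangles of $z$ have no edge in $H$. By Lemma 6 and (1), $z$ is homologous to a simplicial cycle with fewer than $|z|$ triangles. This is a contradiction.

Hence every nontrivial simplicial 2-cycle has more than $\delta^2\Lambda^{-\ell}m^2/3$ triangles. By (FF),
$$\operatorname{sys}_2(M)\ge\frac{\delta^2\Lambda^{-\ell}}{3C_0}\,m^2.$$
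This proves Theorem 3. ∎

## 4. The facets of the 120-cell

We use the standard coordinates for the vertices of the dual 600-cell [Co]. Let $\varphi=(1+\sqrt5)/2$. The facets of the 120-cell are indexed by the binary icosahedral group $S$ of unit quaternions. Two facets $s,t$ are adjacent exactly when $\langle s,t\rangle=\varphi/2$. The group $S$ consists of:

- the subgroup $J_0$ of order 24, formed by the eight signed basis vectors and the sixteen *half-vectors* $\frac12(\pm1,\pm1,\pm1,\pm1)$;
- the 96 vectors obtained from $\frac12(0,\pm1,\pm\varphi^{-1},\pm\varphi)$ by even permutations of the coordinates.

We have $S/\{\pm1\}\cong A_5$, and $J_0/\{\pm1\}$ is a point stabilizer $A_4$.

Let $J_0,J_1,\dots,J_4$ be the cosets $J_0s$. Elements of $J_i$ have *color* $i$. Inner products within a coset lie in $\{0,\pm\frac12,\pm1\}$, so adjacent facets have different colors. Left multiplication by $J_0$ preserves adjacency and each color.

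Divide $J_0$ into three *classes*: the signed basis vectors, the half-vectors with an even number of minus signs, and those with an odd number. Inner products within a class are $0$ or $\pm1$.

A *triad* is a set of three elements of $J_0$ with pairwise inner products $\frac12$. It contains one element of each class.

**Lemma 8.**

*(a) The neighbors in $J_0$ of any $a\in S\setminus J_0$ form a triad, and every triad arises from exactly one $a$. We call it an $i$-triad if $a\in J_i$. Each element of $J_0$ lies in an $i$-triad for each $i\in\{1,2,3,4\}$.*

*(b) Two elements of $J_0$ with inner product $\frac12$ lie in exactly three triads, and these have three different colors.*

*(c) If three distinct elements of $J_0$ lie pairwise in $i$-triads, then they form an $i$-triad.*

*Proof.* (a) Since $\varphi+1+\varphi^{-1}=2\varphi$, the neighbors of $a$ in $J_0$ are one signed basis vector and two half-vectors. The basis vector has the position and sign of the coordinate $\pm\varphi/2$ of $a$. The half-vectors agree in sign with the three nonzero coordinates of $a$. These three vectors form a triad.

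Conversely, a triad consists of a signed basis vector and two half-vectors that agree with its sign and differ from each other in exactly one position. This determines the positions of $\pm\varphi$ and $0$ in $2a$, and all the signs. Evenness of the permutation then determines $a$. The last assertion follows by left multiplication by $J_0$.

(b) By left multiplication, assume that the two elements are $1$ and $h=\frac12(1,\pm1,\pm1,\pm1)$. Their common neighbors have first coordinate $\varphi/2$. The other three coordinates are a cyclic shift of $\frac12(\varphi^{-1},1,0)$, with the signs of $h$. Any two of these three vectors have inner product $(\varphi^2+\varphi^{-1})/4=\varphi/2$. They are therefore adjacent, and have different colors.

(c) By (b), each pair with inner product $\frac12$ *misses* exactly one of the colors $1,\dots,4$. We show that the three pairs in a triad miss three different colors. By left multiplication, it suffices to compare $\{1,h\}$ and $\{1,h'\}$ in a triad $\{1,h,h'\}$.

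The isometry $x\mapsto h^{-1}xh$ fixes $1$ and $h$, and it sends $J_0s$ to $J_0sh$. So if $\{1,h\}$ misses the color $J_0s$, then $J_0sh=J_0s$. That is, $h\in J_0\cap s^{-1}J_0s$. Two distinct point stabilizers in $A_5$ meet in a group of order 3, so this intersection is cyclic of order 6. Its only elements with real part $\frac12$ are $h$ and $h^{-1}$. If $\{1,h'\}$ missed the same color, we would have $h'=h^{-1}$ and $\langle h,h'\rangle=-\frac12$, which is false.

The three elements in (c) form a triad. Its pairs miss three different colors, and none of these is $i$ or the color of the triad. Hence the triad has color $i$. ∎

## 5. Four trees: proof of Theorem 4

Let $P\subset\mathbb H^4$ be the compact right-angled 120-cell. Its reflection group is
$$W=\langle\, r_s\ (s\in S)\mid r_s^2=1,\ \ r_sr_t=r_tr_s\text{ for adjacent }s,t\,\rangle.$$
The subgroup $F=\langle r_v:v\in J_0\rangle$ is a free product of 24 groups of order two. Killing the other generators defines a retraction $\rho:W\to F$.

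Let $\mathcal T$ be the Cayley graph of $F$, a 24-regular tree. The edge $\{x,xr_v\}$ has *type* $v$.

### 5.1 Labels and clusters

Label the edges of $\mathcal T$ by $A,B,C$ as follows. At each vertex, the label of an incident edge will depend only on the class of its type, through a bijection from the three classes to $\{A,B,C\}$. Choose this bijection arbitrarily at the identity, and propagate it by the following rule.

**Swap rule.** On crossing an edge of type $v$, the class of $v$ keeps its label and the other two classes exchange their labels.

The two ends of an edge then give it the same label. Let $F_0$ be the kernel of the homomorphism $F\to\operatorname{Sym}(3)$ that sends $r_v$ to the transposition fixing the class of $v$. The left action of $F_0$ on $\mathcal T$ preserves types and labels.

An edge labeled $A$ is called *1-marked* and *2-marked*. An edge labeled $B$ is *3-marked*, and an edge labeled $C$ is *4-marked*.

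Fix $i\in\{1,2,3,4\}$. An *$i$-leaf* is the trivalent subtree of $\mathcal T$ spanned by a coset $x\langle r_v:v\in\sigma\rangle$, where $\sigma$ is an $i$-triad. A triad meets each class once. So an $i$-leaf $L$ has exactly one $i$-marked edge $e_L(x)$ at each of its vertices $x$.

We now glue together leaves that share a marked edge. Form a graph whose vertices are the pairs $(x,e)$, where $e$ is an $i$-marked edge at $x$. Declare $(x,e_L(x))$ and $(y,e_L(y))$ adjacent whenever $xy$ is an edge of an $i$-leaf $L$.

The projection $(x,e)\mapsto x$ from this graph to $\mathcal T$ is locally injective. To see this, consider a neighbor of $(x,e)$ lying over $y$. If $xy=e$, that neighbor is $(y,e)$. If $xy\ne e$, then at most one $i$-leaf contains both $e$ and $xy$, by Lemma 8(b), and that leaf determines the neighbor.

Each component therefore embeds as a subtree of $\mathcal T$. Call these subtrees *$i$-clusters*. Each $i$-leaf $L$ lifts to one component, and so determines a cluster $\mathcal C(L)$ containing it. Every edge lies in some $i$-leaf, by Lemma 8(a). The construction thus gives the following two properties.

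**(C1)** Each $i$-marked edge lies in exactly one $i$-cluster. An $i$-cluster has exactly one $i$-marked edge at each of its vertices.

**(C2)** If $xy$ is an edge of an $i$-cluster, then $xy$ and the cluster's $i$-marked edges at $x$ and at $y$ lie in a common $i$-leaf.

Call a reduced path in $\mathcal T$ *confined* if, for each $i\in\{1,2,3,4\}$, it either has no $i$-marked edge or lies in a single $i$-cluster. The swap rule is designed to make confined paths scarce.

**Lemma 9.** *There are at most $24^3$ confined paths of a given length with a given initial vertex.*

*Proof.* Consider a confined path. Properties (C1) and (C2) give the following.

(†) If one of two consecutive edges is $i$-marked, their types lie in a common $i$-triad.

Every edge is marked for some $i$. So consecutive edges have types in different classes, and hence have different labels.

Let $e_0,e_1,e_2$ be consecutive edges, in either direction along the path. Let their types be $v_0,v_1,v_2$, and let $y$ be the common vertex of $e_1$ and $e_2$.

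Suppose that $e_0$ is $i$-marked, so that the path lies in an $i$-cluster. Let $\sigma_i=\{v_0,v_1,p_i\}$ be the unique $i$-triad containing $v_0$ and $v_1$. By (C2), the cluster's marked edge at $y$ has its type in $\sigma_i$. By the swap rule, this type is $p_i$. In particular:

(‡) If $e_2$ has the same label as $e_0$, then $v_2=p_i$.

We claim that $e_0$ cannot have label $A$. Suppose it does. If $e_2$ also has label $A$, then (‡) gives $p_1=p_2$, and so $\sigma_1=\sigma_2$. This is impossible, since a triad has only one color. Hence $e_0,e_1,e_2$ carry all three labels.

By (†) and Lemma 8(b), the pair $\{v_1,v_2\}$ lies in an $i$-triad for at least one $i\in\{1,2\}$. Fix such an $i$. We have $v_2\ne p_i$, because $e_2$ is not $i$-marked. The pair $\{v_1,p_i\}$ lies in $\sigma_i$. The pair $\{v_2,p_i\}$ lies in an $i$-triad, by (C2) applied to $e_2$.

By Lemma 8(c), $\{v_1,v_2,p_i\}$ is an $i$-triad. It shares two elements with $\sigma_i$, so it equals $\sigma_i$ by Lemma 8(b). Thus $v_2=v_0$.

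But each of the four colors marks one of $e_0,e_1,e_2$. By (†), the pair $\{v_0,v_1\}=\{v_1,v_2\}$ then lies in triads of all four colors. This contradicts Lemma 8(b), and the claim follows.

In a path of length at least four, every edge is an end edge of some subpath of length three. So a confined path of length at least four has no label $A$, and its labels alternate between $B$ and $C$. By (‡), it is determined by its length and its first two edges. For lengths at most three the bound is trivial. ∎

### 5.2 The tree of blocks and clusters

An *$i$-block* is a component of $\mathcal T$ after the interiors of the $i$-marked edges are removed. Let $\mathcal B_i$ be the bipartite graph whose vertices are the $i$-blocks and the $i$-clusters, with a block joined to a cluster when they meet.

Contracting all blocks in $\mathcal T$ gives a tree whose edges are the $i$-marked edges. By (C1), the images of the clusters are subtrees that partition its edge set. It follows that $\mathcal B_i$ is a tree, and that it has the following property.

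**(C3)** If the $i$-marked edges of a reduced path in $\mathcal T$ belong to exactly $t$ clusters, then the blocks of its endpoints are at distance $2t$ in $\mathcal B_i$.

The group $F_0$ acts on $\mathcal B_i$. It has finitely many orbits on the vertices of $\mathcal T$ and on the pairs $(x,e)$. Each vertex belongs to one block, and each pair to one cluster. So the stabilizer of a block or cluster acts properly and cocompactly on that subtree, and is finitely generated.

By M. Hall's theorem [Ha], finitely generated subgroups of a finitely generated virtually free group are separable. Thus the vertex stabilizers of $\mathcal B_i$ are separable in $F_0$.

### 5.3 The manifold and the trees $T_i$

Let $\kappa:W\to\mathbb Z_2^5$ count the generators of each color modulo 2. Put
$$\Gamma=\ker\kappa\cap\rho^{-1}(F_0),\qquad M_0=\Gamma\backslash\mathbb H^4.$$
A nontrivial torsion element of $W$ is conjugate to a product of distinct, pairwise adjacent generators. These have different colors, so $\ker\kappa$ is torsion-free. It also preserves orientation. Hence $M_0$ is a closed orientable hyperbolic manifold.

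We recall some standard facts about the tessellation of $\mathbb H^4$ by the chambers $wP$; see [Da].

- Each wall has a type $s\in S$, and hence a color. Distinct walls meet only if their types are adjacent.
- If $wP$ has a facet in a wall of type $s$, then the chambers with a facet in that wall are those indexed by $wW_s$. Here $W_s$ is generated by $r_s$ and the $r_t$ with $t$ adjacent to $s$.
- A *gallery* is a path in the Cayley graph of $W$. A shortest gallery crosses exactly the walls that separate its endpoints, once each.

Fix $i\in\{1,2,3,4\}$. The walls of color $i$ are pairwise disjoint. Let $\Theta_i$ be their dual tree, whose vertices are the components $Q$ of their complement. The stabilizer of $Q$ in $W$ is conjugate to $\langle r_s:s\notin J_i\rangle$. This is a retract of the residually finite group $W$, so it is separable.

Let $N$ be a wall of type $a\in J_i$, with adjacent chambers indexed by $wW_a$. By Lemma 8(a), $\rho(wW_a)$ is the vertex set of an $i$-leaf $L_N$. Write $\mathcal C_N=\mathcal C(L_N)$.

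Define $T_i$ as follows. Take one copy $\{Q\}\times\mathcal B_i$ for each vertex $Q$ of $\Theta_i$. For each wall $N$ of color $i$, lying between $Q$ and $Q'$, add an edge from $(Q,\mathcal C_N)$ to $(Q',\mathcal C_N)$. This joins trees in the pattern of a tree, so $T_i$ is a tree. Both coordinate maps
$$T_i\to\Theta_i,\qquad T_i\to\mathcal B_i$$
are 1-Lipschitz.

The group $\Gamma$ acts on $T_i$ by $\gamma(Q,\beta)=(\gamma Q,\rho(\gamma)\beta)$. There are no inversions. Indeed, blocks are never sent to clusters, and an element that exchanges adjacent vertices of $\Theta_i$ has an odd number of generators of color $i$.

The stabilizer of $(Q,\beta)$ is
$$\Gamma\cap\operatorname{Stab}_W(Q)\cap\rho^{-1}(\operatorname{Stab}_{F_0}\beta).$$
Separability is preserved by preimages and intersections. This proves (T1).

### 5.4 Polynomial growth

Define a $\Gamma$-equivariant map $\theta_i:W\to T_i$ by
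$$\theta_i(w)=\big(\text{the component containing the interior of }wP,\ \ \text{the $i$-block containing }\rho(w)\big).$$
Adjacent chambers have images at distance at most 3.

**Lemma 10.** *Fix an integer $D\ge1$. Consider the galleries of length at most $r$ from $w_0$ along which every $\theta_i$ stays within distance $D$ of $\theta_i(w_0)$. The number of their endpoints is bounded by a polynomial in $r$ that depends only on $D$.*

*Proof.* Let $\alpha$ be such a gallery, and let $\omega$ be a shortest gallery with the same endpoints. Then $\omega$ has length at most $r$.

Projecting to $\Theta_i$ shows that at most $D$ walls of color $i$ separate the endpoints, for each $i\in\{1,2,3,4\}$. So $\omega$ has at most $4D$ steps of nonzero color. These divide it into at most $4D+1$ stretches made of steps of color 0. The retraction $\rho$ maps each stretch to a reduced path in $\mathcal T$ with the same sequence of types.

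For $v\in J_0$ we have $\rho(W_v)=\langle r_v\rangle$. So all steps that cross a given wall of color 0 project to the same edge of $\mathcal T$. The gallery $\alpha$ crosses every wall that $\omega$ crosses. Hence the projection of each nonempty stretch is contained in $\rho(\alpha)$.

The $i$-blocks of all vertices of $\rho(\alpha)$ lie within distance $D$ in $\mathcal B_i$ of the block of $\rho(w_0)$. So the endpoints of a projected stretch have blocks at distance at most $2D$. By (C3), its $i$-marked edges belong to at most $D$ clusters.

For each of these clusters, cut the projected stretch just before the first and just after the last of its $i$-marked edges in that cluster. Clusters are subtrees, so each resulting piece lies in an $i$-cluster or has no $i$-marked edge. Doing this for all four values of $i$ divides the projected stretch into at most $8D+1$ confined paths.

Thus $\omega$ is a concatenation of at most $4D+(4D+1)(8D+1)$ pieces. Each piece is a single step or is determined by a confined path. Given its starting point, there are at most $120+24^3(r+1)$ choices for each piece, by Lemma 9. This gives a polynomial bound. ∎

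It remains to pass from chambers to a triangulation. The group $\Gamma$ acts freely and cocompactly on $\mathbb H^4$, and $T_i$ is contractible. So there is an equivariant continuous map $\mathbb H^4\to T_i$. By equivariant simplicial approximation, a sufficiently fine smooth triangulation $K$ of $M_0$ admits equivariant simplicial maps $f_i:\widetilde K\to T_i$ for all four $i$.

Choose equivariantly, for each vertex $u$ of $\widetilde K$, a chamber $w(u)P$ containing it. By cocompactness there is a constant $C$ such that:

- adjacent vertices have chambers at gallery distance at most $C$;
- $f_i(u)$ is within distance $C$ of $\theta_i(w(u))$;
- each chamber contains at most $C$ vertices.

A path as in (T2) therefore gives a gallery of length at most $Cr$ from $w(u)$, along which every $\theta_i$ stays within distance $D+5C$ of its initial value. Lemma 10 now gives (T2). This proves Theorem 4. ∎

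## 6. Proofs of Theorem 1 and Corollary 2

Let $M_0$ be the manifold of Section 5.3. It is arithmetic, because the reflection group of the right-angled 120-cell is arithmetic [ALR, Lemma 3.3]. By Theorems 3 and 4, for every large $m$ it has a connected cover $M$ with
$$\operatorname{vol}M\le Cm^4,\qquad\operatorname{sys}_2(M)\ge cm^2.$$
Hence $\operatorname{sys}_2(M)\ge c'(\operatorname{vol}M)^{1/2}$.

The homology bound is obtained as in [GL]. The Gauss–Bonnet–Chern theorem gives $\chi(M)=\frac{3}{4\pi^2}\operatorname{vol}M$. The odd Betti numbers contribute negatively to $\chi(M)$, so
$$\dim H_2(M)\ge\chi(M)-2.$$
Each right-angled 120-cell contributes $17/2$ to $\chi(M)$. In particular, $H_2(M)\neq0$.

A nonzero class is represented by a set of triangles, so $\operatorname{sys}_2(M)\le C'\operatorname{vol}M$. Thus $\operatorname{vol}M\to\infty$ as $m\to\infty$. This proves Theorem 1.

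For the corollary, $n$ is proportional to the volume, so $k=\Omega(n)$. The codes are LDPC because their triangulations cover a fixed one. Finally, [GL, Proposition 3] shows that, for covers of a fixed triangulated closed Riemannian 4-manifold, the distance of the code on triangles is at least a constant times $\operatorname{sys}_2$. That statement accounts for both cycles and cocycles, by Poincaré duality. Hence $d=\Omega(\sqrt n)$. ∎
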